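# Sasaki–Einstein Metrics, Homotopy Spheres and Highly Connected Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $M$ be a closed $(n-2)$-connected $(2n-1)$-manifold, $n\ge 3$, which has torsion-free homology and bounds a parallelizable manifold. We prove that $M$ admits a Sasaki–Einstein metric if and only if $(n-1)b_{n-1}(M)$ is even, and that it then admits infinitely many families of them. The result holds for every such diffeomorphism type. Homotopy spheres are the case $b_{n-1}=0$. In dimensions 7 and 11 we obtain a complete list of the highly connected Sasaki–Einstein manifolds with torsion-free homology.

## 0. Introduction

Wraith [Wr] constructed metrics of positive Ricci curvature on all homotopy spheres that bound parallelizable manifolds. Boyer, Galicki and Nakamaye [BGN] showed that these spheres also carry Sasakian metrics of positive Ricci curvature. Boyer, Galicki and Kollár [BGK] found Sasaki–Einstein metrics on many of them and conjectured that all of them have one. Liu, Sano and Tasin [LST] proved the conjecture, and obtained infinitely many families on each sphere.

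These spheres are the simplest members of a larger class. For $n\ge3$ let $\mathcal B_n$ consist of the closed $(n-2)$-connected $(2n-1)$-manifolds which have torsion-free homology and bound a parallelizable manifold. Write $k=b_{n-1}$. A Sasakian manifold has even odd-degree Betti numbers below the middle dimension [Fuj, BlG], so $k$ must be even when $n$ is.

For $n=3$ every member of $\mathcal B_3$ is Sasaki–Einstein [Ko2], with infinitely many families [CS]. For $n\ge4$ and $k>0$ much less was known. Boyer and Galicki [BG] found Sasakian metrics of positive Ricci curvature for every permitted $k$, but in general on only some of the diffeomorphism types. For instance, in dimension 7 with $k=14$ they reach one of the 28. Recently Jeong, Kim, Park and Won [JKPW] found, for each even $k$, a Sasaki–Einstein manifold homeomorphic to the $k$-fold connected sum of $S^3\times S^4$. They ask whether every smooth structure can be reached.

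We show that parity is the only obstruction, in all dimensions.

**Theorem A:** *For $n\ge3$ and $M\in\mathcal B_n$ the following are equivalent:*

1. *$M$ admits a Sasakian structure.*
2. *$(n-1)\,b_{n-1}(M)$ is even.*
3. *$M$ admits a sequence of Sasaki–Einstein metrics whose volumes tend to zero.*

*In this case Sasaki–Einstein metrics occur in infinitely many components of the moduli space of Einstein metrics on $M$.*

Let $P_k$ be the connected sum of $k$ copies of $S^{n-1}\times S^n$, with $P_0=S^{2n-1}$. Let $T_1S^n$ be the unit tangent bundle of $S^n$. In explicit terms the existence statement reads as follows.

**Theorem B:** *Let $n\ge3$ and $\Sigma\in bP_{2n}$. There are infinitely many families of Sasaki–Einstein metrics on $P_k\#\Sigma$ for all even $k\geq 0$. If $n$ is odd, the same holds for $P_k\#\Sigma$ and $P_k\#T_1S^n$ for all $k\ge0$.*

For $k>0$ most of these manifolds were not covered by the results above even for positive Ricci curvature in the Sasakian category. In two dimensions the hypothesis on the coboundary can be removed.

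**Theorem C:** *Let $n=4$ or $6$. A closed $(n-2)$-connected $(2n-1)$-manifold with torsion-free homology is Sasaki–Einstein if and only if it is diffeomorphic to $P_k\#\Sigma$ with $k$ even and $\Sigma$ a homotopy sphere.*

Our manifolds are links of polynomials
$$x_0^2+x_1^2+h(z)\quad(n\text{ odd}),\qquad x_0^2+x_1^3+x_2^6+h(z)\quad (n\text{ even}),$$
where $h$ is a sum of chains and loops with large, nearly equal exponents. Special cases of the first form appear in [CS, BG, LST], and of the second in [JKPW].

There are two main new ingredients. Theorem 2.1 is a K-stability criterion for such polynomials. Lemma 4.1 implies that, in our families, adding a sufficiently divisible integer to all exponents of $h$ does not change the signature modulo a given number. We can therefore adjust the smooth structure using a plane curve singularity, and make the link Einstein afterwards. The idea of specializing a quasi-polynomial signature to small exponents is due to [LST], where it is carried out by explicit summation for one Brieskorn family. We quote the case $k=0$, $n$ even, from [LST]. All other cases are proved here.

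The hypothesis on torsion cannot simply be omitted, as Kollár's obstructions in dimension 5 show [Ko1]. We do not decide whether a homotopy sphere outside $bP_{2n}$ can be Sasakian.

## 1. Highly Connected Manifolds and Links

Every $M\in\mathcal B_n$ bounds an $(n-1)$-connected parallelizable manifold $W$. By Wall [Wa], $W$ is determined by the intersection form on $H=H_n(W)$ and, for odd $n\ne3,7$, a quadratic refinement $\psi:H/2H\to\mathbb Z_2$. The cokernel of the form is $H_{n-1}(M)=\mathbb Z^k$. So $H$ is the sum of a radical of rank $k$ and a unimodular lattice. Splitting $W$ accordingly gives the following known classification (see [BG, Section 1]).

**Proposition 1.1:**

- *(a) If $n$ is even, then $M\cong P_k\#\frac{\tau}{8}\Sigma_1$, where $\tau$ is the signature of $W$ and $\Sigma_1$ is the Milnor generator of $bP_{2n}$.*
- *(b) If $n=3$ or $7$, then $M\cong P_k$.*
- *(c) For other odd $n$, if $\psi$ is nonzero on the radical, then $M\cong P_{k-1}\#T_1S^n$. Otherwise $M$ is $P_k$, or its sum with the Kervaire sphere, according as the Arf invariant of $\psi$ is $0$ or $1$.*

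Let $f$ be a weighted homogeneous polynomial with an isolated singularity, normalized to have degree 1 and weights $w_i$. Denote its Milnor lattice, monodromy and Seifert form by $H_f$, $T_f$ and $V_f$. The form $V_f$ is unimodular and $T_f$-invariant, and $V_f^{-1}V_f^t=\pm T_f^{\pm1}$. For a sum $f\oplus f'$ in disjoint variables, all three are tensor products, up to the sign of $V$ [Sak].

If $f$ has $n+1$ variables, its link $L_f$ is $(n-2)$-connected and bounds the parallelizable Milnor fibre. Moreover $H_{n-1}(L_f)=\operatorname{coker}(1-T_f)$ [Mil]. For odd $n\ne 3,7$ the form $\psi$ is $\psi_f(x)=V_f(x,x)\bmod 2$ [Lev].

The spectrum of $f$ is the multiset of exponents in
$$\operatorname{Sp}_f=\sum_\beta t^\beta=\prod_i\frac{t^{w_i}-t}{1-t^{w_i}}. \tag{1.2}$$
The eigenvalues of $T_f$ are the $e^{2\pi i\beta}$. For even $n$, Steenbrink [St] showed that the signature is
$$\tau(f)=\pm\sum_\beta \operatorname{sgn}\sin\pi\beta. \tag{1.3}$$

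The polynomial
$$z_1^{a_1}z_2+\dots+z_{N-1}^{a_{N-1}}z_N+z_N^{a_N}z_1^{\epsilon}$$
is a *chain* if $\epsilon=0$ and a *loop* if $\epsilon=1$. Its exponent vectors are the rows of a matrix $A$, and $Aw=\mathbf 1=(1,\dots,1)^t$.

Let $\nu_m(f)$ be the multiplicity of a primitive $m$-th root of unity as an eigenvalue of $T_f$. Call $f$ *admissible* if it is a sum of chains and loops in disjoint variables and $\nu_m\le\nu_1$ for every prime power $m$.

**Lemma 1.4:** *(a) If $f$ is admissible, then $\operatorname{coker}(1-T_f)=\mathbb Z^{\nu_1}$.*

*(b) If $f,f'$ are admissible and their monodromies have coprime orders, then $f\oplus f'$ is admissible and $\nu_1(f\oplus f')=\nu_1(f)\nu_1(f')$.*

**Proof:** Hertling and Mase [HM, Theorem 1.3] proved Orlik's conjecture for sums of chains and loops. It says that $H_f\cong\bigoplus_j\mathbb Z[t]/(p_j)$, where $p_j=\prod_{\nu_m\ge j}\Phi_m$. For $j\le\nu_1$ we have $p_j(1)=0$. For $j>\nu_1$ no prime power $m$ occurs in $p_j$, so $p_j(1)=1$. This gives (a).

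In (b), a product of eigenvalues has order 1 only if both factors are 1. It has prime power order only if one factor is 1. ∎

The polynomial $x_0^2+x_1^2$ is admissible, with trivial monodromy and $\nu_1=1$. The polynomial $g=x_0^2+x_1^3+x_2^6$ has
$$\operatorname{Sp}_g=t+t^{7/6}+2t^{8/6}+2t^{9/6}+2t^{10/6}+t^{11/6}+t^2. \tag{1.5}$$
So it is admissible, with monodromy of order 6 and $\nu_1=2$.

For a chain or a loop let $d_j$ be the denominator of $w_j$. Since $a_jw_j+w_{j+1}=1$, we have $d_{j+1}\mid d_j$. For a loop all the $d_j$ are equal.

**Lemma 1.6:** *Let $N$ be even.*

*(a) A loop with $a_1\cdots a_N-1=\gamma d_1$ is admissible, with $\nu_1=\gamma+1$.*

*(b) A chain with $a_j\cdots a_N=\gamma d_j$ for all $j<N$ is admissible, with $\nu_1=\gamma$. If $m$ divides $d_{N-1}$ but not $d_N$, then $\nu_m=\gamma$.*

**Proof:** Let $\Lambda_d$ be the divisor of $t^d-1$. By Milnor and Orlik [MO], the divisor of the characteristic polynomial is $\prod_j\bigl(\Lambda_{d_j}/(d_jw_j)-1\bigr)$. Use $\Lambda_d\Lambda_{d'}=d'\Lambda_d$ for $d'\mid d$, and $1-w_{j+1}=a_jw_j$. For a loop the product becomes $\gamma\Lambda_{d_1}+1$. For a chain it becomes
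$$\gamma\,(\Lambda_{d_1}-\Lambda_{d_2}+\dots+\Lambda_{d_{N-1}})-\Lambda_{d_N}+1 .$$
The indices $j$ with $m\mid d_j$ form an initial segment, and the claims follow. ∎

## 2. Sasaki–Einstein Metrics on Links

For a log Fano pair $(Z,B)$ and a divisorial valuation $v$, let $A_B(v)$ be the log discrepancy. Let $S_{-K_Z-B}(v)$ be the expected vanishing order. We use four known facts.

- The pair is K-semistable if and only if $A_B(v)\ge S_{-K_Z-B}(v)$ for all $v$. It is K-stable, hence K-polystable, if the inequality is always strict [Fu, Li, BX].
- A toric log Fano pair is K-semistable if the barycenter of its polytope is the origin [BB, Be].
- K-polystability is inherited by crepant finite Galois covers [LZ, Theorem 1.2].
- If the Fano orbifold $L_f/S^1$, viewed as a log pair, is K-polystable, then $L_f$ is Sasaki–Einstein ([CS]; see [LST, Section 2.3]).

**Theorem 2.1:** *Let $r\ge1$, let $b_0,\dots,b_r$ be positive integers with $\sum 1/b_j=1$, and let $N\ge 2$. Let $h=\sum_{i=1}^Nz^{m_i}$ have an isolated singularity in $\mathbb C^N$, linearly independent exponent vectors $m_i$, and weights $w_i<1$. Put*
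$$n=r+N,\qquad \lambda=\frac1n\sum w_i,\qquad c_i=1-\frac{\lambda}{w_i}.$$
*Suppose that $\lambda<1/b_j$ for all $j$, that $c_i>r\lambda$ for all $i$, and that $(c_1,\dots,c_N)=\sum\theta_im_i$ with all $\theta_i>0$. Then the link of $F=\sum_j x_j^{b_j}+h$ admits a Sasaki–Einstein metric.*

**Proof:** Put $u_j=x_j^{b_j}$, which has weight 1, and let
$$Z=\operatorname{Proj}\ \mathbb C[u_0,\dots,u_r,z]/(u_0+\dots+u_r+h).$$
Eliminating any one $u_j$ exhibits $Z$ as a weighted projective space of dimension $n-1$.

For homogeneous $f$ let $D_f$ be the $\mathbb Q$-divisor $\frac1m\operatorname{div}(f^m)$, with $m$ sufficiently divisible. Write $v(f)=v(D_f)$, and let $S$ be the expected vanishing order for the class of weight 1.

Fix $v=\operatorname{ord}_E$. Renumber so that $v(u_0)\le v(u_j)$ for all $j$, and eliminate $u_0$. Let $y$ run over the remaining coordinates $u_1,\dots,u_r,z_1,\dots,z_N$, with weights $w_y$. Let $\partial$ be the reduced toric boundary, and put $a=A_\partial(v)\ge0$.

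The orbifold $L_F/S^1$ is a crepant Galois cover of $(Z,B)$, where
$$B=\partial-\sum_yD_y+\sum_{j=0}^r\Bigl(1-\frac1{b_j}\Bigr)D_{u_j}.$$
This pair does not depend on the numbering, and $-K_Z-B$ has weight $n\lambda$. It suffices to prove $A_B(v)>n\lambda S(v)$. Since $1-1/b_0=\sum_{j\ge1}1/b_j$,
$$A_B(v)=a+\sum_{j\ge1}\frac{v(u_j)-v(u_0)}{b_j}+\sum_i v(z_i). \tag{2.2}$$

Let $\omega=\min w_i$. The toric pair $\bigl(Z,\ \partial-\sum_y\frac{\omega}{w_y}D_y\bigr)$ has coefficients in $[0,1)$. Its polytope is the simplex $\{l\ge0:\sum l_yw_y=n\omega\}$, with origin at the point $l_y=\omega/w_y$. This point is the barycenter, so the pair is K-semistable. Hence
$$nS(v)\le\frac a\omega+\sum_{j\ge1}v(u_j)+\sum_i\frac{v(z_i)}{w_i}. \tag{2.3}$$

Next let $\mu=\min_i v(z^{m_i})$, attained at $i=1$, say. We claim that
$$v(u_0)\le v(h)\le\mu+a. \tag{2.4}$$
The first inequality holds because $h=-\sum u_j$.

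For the second, consider the $n-1$ independent characters $\chi_i=z^{m_i}/z^{m_1}$ for $i\ge2$, and $u_j/z^{m_1}$ for $j\ge1$. The wedge $\Omega$ of their logarithmic differentials is an invariant volume form on the torus, so $a=1+v(\Omega)$. Put $\varphi=h/z^{m_1}=1+\sum\chi_i$. If $v(\varphi)=0$ there is nothing to prove. Otherwise $v(\chi_i)=0$ for some $i$. Substituting $d\varphi$ for $d\chi_i$ writes $\Omega$ as $\varphi/\chi_i$ times a wedge of logarithmic differentials. Such a wedge has at most a simple pole along $E$. Thus $a\ge v(\varphi)=v(h)-\mu$, which proves (2.4).

Pairing $\sum\theta_im_i$ with $w$ gives $\sum\theta_i=\sum c_iw_i=r\lambda$. So (2.2) and (2.3) yield
$$\begin{aligned}A_B(v)-n\lambda S(v)\ \ge\ &(\min c_i-r\lambda)\,a+\sum_{j\ge1}\Bigl(\frac1{b_j}-\lambda\Bigr)\bigl(v(u_j)-v(u_0)\bigr)\\&+\sum_i\theta_i\bigl(v(z^{m_i})-\mu\bigr)+r\lambda\bigl(\mu+a-v(u_0)\bigr).\end{aligned}$$
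Every term is nonnegative. If all of them vanish, then $a=0$ and $v$ vanishes on our $n-1$ characters. But then $\Omega$ is regular along $E$, so $a\ge1$, a contradiction. ∎

**Corollary 2.5:** *Fix the $b_j$ and $N\ge2$. Consider a sequence of sums $h$ of chains and loops in $N$ variables, with exponents $a_i=(1+o(1))t$, where $t\to\infty$. Then $L_F$ is eventually Sasaki–Einstein, and its volume tends to zero.*

**Proof:** The exponent matrix is $t(I+o(1))$. So $tw_i\to1$, $t\lambda\to N/n$, $c_i\to r/n$ and $t\theta_i\to r/n$, and Theorem 2.1 applies. The volume formula for hypersurface links [GMSY] gives
$$\frac{\operatorname{Vol}(L_F)}{\operatorname{Vol}(S^{2n-1})}=\lambda^n\,\frac{\prod b_j}{\prod w_i}=O(t^{-r}).\qquad ∎$$

## 3. Dimension $4m+1$

Throughout this section $n$ is odd. For a unit $c$ of $\mathbb Z_{(2)}$, put $e(c)=0$ if $c\equiv\pm1\pmod 8$ and $e(c)=1$ otherwise.

**Lemma 3.1:** *Let $V$ be a unimodular bilinear form over $\mathbb Z_{(2)}$, and put $T=V^{-1}V^t$ and $\psi(x)=V(x,x)\bmod2$.*

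*(a) If $G$ is an isometry of odd order, then $V$ is the orthogonal sum of its restrictions to $\ker(1-G)$ and $\operatorname{im}(1-G)$.*

*(b) If $\det(1-T^2)$ is a unit, then $\psi$ is nondegenerate and $\operatorname{Arf}\psi=e(\det(1-T^2))$.*

**Proof:** Part (a) follows by averaging over $G$. For (b), note that
$$\det(V+V^t)\det(V-V^t)=(\det V)^2\det(1-T^2),$$
and that $\det(V-V^t)$ is a square. Now use the formula $\operatorname{Arf}\psi=e(\det(V+V^t))$ [Lev]. ∎

In applying (b) we use that, for $m>1$, the value $\Phi_m(1)$ is $\ell$ if $m$ is a power of a prime $\ell$, and is 1 otherwise.

**Proposition 3.2:** *For odd $n$, every $M\in\mathcal B_n$ satisfies condition 3 of Theorem A.*

**Proof:** We take $F=x_0^2+x_1^2+h_1(z_1,z_2)+h_2$. Let $p$ be large and even. The curve $h_1$ is one of
$$\text{(I)}\ \ z_1^{k(p+1)}z_2+z_2^{kp+1}\quad(k\ge1),\qquad\quad\text{(II)}\ \ z_1^{\gamma p}+z_2^{\gamma\ell}\quad(\gamma=k+1),$$
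where $\ell>p>\gamma$ is prime.

Both curves are admissible with $\nu_1=k$. For (I) this is Lemma 1.6. For (II) the divisor is $\gamma\Lambda_{\gamma p\ell}-\Lambda_{\gamma p}-\Lambda_{\gamma\ell}+1$, and every prime power dividing $\gamma p\ell$ divides $\gamma p$ or $\gamma\ell$.

If $n=3$ we omit $h_2$. Otherwise choose primes $t'>t$ larger than the exponents of $h_1$, with $t\equiv1\pmod8$. Let $h_2$ be the chain in $n-3$ variables whose next to last exponent is $t'$ and whose other exponents are $t$. Read from the end, its weights have denominators $t,\ tt',\ t^2t',\ t^3t',\dots$. By Lemma 1.6 it is admissible, with $\nu_1=\nu_{t'}=1$.

Lemma 1.4 now shows that $L_F\in\mathcal B_n$, with Betti number $k$. By the prime number theorem in progressions, all exponents of $h_1+h_2$ can be made asymptotically equal as $p\to\infty$, with $\ell$ and $t'$ in any prescribed odd classes modulo 8. Corollary 2.5 then applies. This finishes the proof for $n=3,7$. For other $n$ we must realize the three possibilities in Proposition 1.1(c).

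Apply Lemma 3.1 with $G=1\otimes T_{h_2}$. The invariant part of $H_{h_2}$ has rank one and carries a unit form. Hence $\psi_F=\psi_{h_1}\perp\psi'$. On the second summand,
$$\det(1-T^2)=\prod(1-\xi^2\zeta^2),$$
where $\xi$ runs over the eigenvalues of $T_{h_1}$ and $\zeta\neq1$ over those of $T_{h_2}$. Only $\xi=\pm1$ contribute. So the product is a power of $t$ times $(t')^{\nu_1(h_1)+\nu_2(h_1)}$.

The last exponent has the parity of $\operatorname{rk}H_{h_1}$. This is the parity of $k$, since the intersection form of $h_1$ is skew with radical of rank $k$. Therefore $\psi'$ is nondegenerate, and
$$\operatorname{Arf}\psi'=k\,e(t'). \tag{3.3}$$

The radical of $H_{h_1}$ is generated by the boundary circles $K$ of the Milnor fibre. Up to sign, $V(K,K)$ is the total linking number of $K$ with the other components. In case (I), a branch $z_1^{p+1}=cz_2^p$ has total linking number $(k-1)p(p+1)+(p+1)$, which is odd. So $L_F\cong P_{k-1}\#T_1S^n$.

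In case (II) all linking numbers equal $p\ell$, which is even. So $\psi_F$ vanishes on the radical, and it remains to obtain both Arf invariants.

The Seifert lattice of $z^a$ is the group ring of the cyclic group of order $a$ modulo the norm element. Its form is $\pm\langle x,(1-T)y\rangle$, where $T$ is the generator and the group elements are orthonormal. For $a=\gamma\ell$, the invariants of $T^\gamma$ over $\mathbb Z_{(2)}$ thus carry $\ell$ times the form of $z^\gamma$. Lemma 3.1 gives $\psi_{h_1}=\psi_0\perp\psi''$, where $\psi_0$ depends only on $\gamma$ and $p$.

On the second summand, $\det(1-T^2)=\ell^{\,c}$, where $c$ counts the pairs $(\xi,\zeta)$ with
$$\xi^{\gamma p}=\zeta^\gamma=1,\qquad \xi\ne1,\qquad \xi\zeta=\pm1.$$
Thus $c=2\gamma-1$ for odd $\gamma$, and $c=2\gamma-2$ for even $\gamma$. Together with (3.3) this gives
$$\operatorname{Arf}\psi_F=\operatorname{Arf}\psi_0+(k+1)\,e(\ell)+k\,e(t').$$
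For each $p$, the choices $\ell\equiv t'\equiv1$ and $\ell\equiv t'\equiv3\pmod8$ give the two different values. ∎

## 4. Lattice Points and Large Exponents

Let $A$ be the exponent matrix of a chain or a loop, where now $a_i=1$ is allowed. Assume that $A+sI$ is invertible for all integers $s\ge0$, and put $w(s)=(A+sI)^{-1}\mathbf 1$. For rational $x>0$ define
$$B_x(s)=\#\{\,l\in\mathbb Z^N:\ 1\le l_i\le a_i+s,\ \ l\cdot w(s)<x\,\}.$$

**Lemma 4.1:** *Suppose that $x\notin\mathbb Z$, and that for some $s_0\geq 1$ we have $l\cdot w(s)\ne x$ for all $l\in\mathbb Z^N$ and all $s\in s_0\mathbb Z_{\ge0}$. Then for some multiple $s_1$ of $s_0$, the function $m\mapsto B_x(ms_1)$ is a polynomial on $\mathbb Z_{\ge0}$. In particular, for any $Q\geq 1$, we have $B_x(s)\equiv B_x(0)\pmod Q$ for all sufficiently divisible $s$.*

The point is that the polynomial is valid all the way down to $s=0$.

**Proof:** *Step 1: the count is a degree.* Let $E=A^t$, so that $(Ey)_i=a_iy_i+y_{i-1}$ with $y_0=\epsilon y_N$. Put $|y|=\sum y_i$. If $l=(E+sI)y$, then $l\cdot w(s)=|y|$. Let
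$$C=[0,1]^N,\qquad P=\{y\in C:|y|\le x\},\qquad \Pi=\{y\in C:|y|=x\}.$$
For small $\delta>0$ put $\theta(y)=\delta\,\bigl||y|-x\bigr|\in[0,1]$, and define on $C$
$$G(y)_i=a_iy_i+(1-\theta)y_{i-1}+\theta/2,\qquad \Psi_s(y)=sy+G(y).$$
Let $s\in s_0\mathbb Z_{\ge0}$. On $\Pi$ we have $\Psi_s=E+sI$, which misses $\mathbb Z^N$ by hypothesis. At a point outside $\Pi$ with $y_i\in\{0,1\}$, we have $G(y)_i\notin\mathbb Z$. So $\Psi_s(\partial C\cup\Pi)$ misses $\mathbb Z^N$.

The linear homotopy from $\Psi_s$ to $y\mapsto\bigl((a_i+s)y_i+\frac12\bigr)_i$ keeps $\partial C$ away from $\mathbb Z^N$. Hence the degree of $\Psi_s|_C$ at $l$ is 1 if $1\le l_i\le a_i+s$ for all $i$, and is 0 otherwise.

The degrees on the two sides of $\Pi$ do not depend on $\delta$. As $\delta\to0$, all preimages of $l$ tend to $(E+sI)^{-1}l$, so they lie on the side determined by $l\cdot w(s)$. Therefore
$$B_x(s)=\sum_{l\in\mathbb Z^N}\deg(\Psi_s,P,l). \tag{4.2}$$

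*Step 2: an adapted triangulation.* For a relatively open polytope $\sigma$, let $W_\sigma$ be the vector space parallel to it. We claim that $P$ has a rational triangulation in which every open simplex $\sigma\subset\partial P$ satisfies
$$G(\sigma)\cap(\mathbb Z^N+W_\sigma)=\emptyset. \tag{4.3}$$
This condition passes to subdivisions, so a finite partition of $\partial P$ into rational polytopes is enough. Outside $\Pi$, a cell in a face $y_i\in\{0,1\}$ satisfies (4.3) by its $i$-th coordinate.

Inside $\Pi$, where $G=E$, we use induction on $\dim\sigma$. The set $\sigma\cap E^{-1}(\mathbb Z^N+W_\sigma)$ is a finite union of sections of $\sigma$ by rational affine subspaces. If they are all proper, cut $\sigma$ along hyperplanes containing them. The pieces of top dimension satisfy (4.3), and the others are covered by induction.

Otherwise $E\sigma$ lies in a single lattice translate of $W_\sigma$. For sufficiently divisible $s$ the same holds for $(E+sI)\sigma$. As $s$ grows, this set contains arbitrarily large balls in that translate, so it contains a lattice point. This contradicts the hypothesis, and the claim follows.

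*Step 3: a diagonal approximation.* We use the Alexander–Whitney homotopy. Pass to the barycentric subdivision, and let $s_1$ be a multiple of $s_0$ clearing the denominators of its vertices. Write $y\in P$ as $\sum\eta_jv_j$, where $v_j$ is the barycenter of a $j$-simplex in a flag. Let $\hat y$ be the step function on $[0,1]$ taking the values $v_0,\dots,v_N$ on consecutive intervals of lengths $\eta_0,\dots,\eta_N$. For $0\le u\le\frac12$, let $y_u^-$ and $y_u^+$ be the means of $\hat y$ on $[0,1-u]$ and on $[u,1]$. They depend continuously on $(y,u)$, and $y_0^\pm=y$.

If $y$ lies in an open simplex $\sigma\subset\partial P$ of the original triangulation, then $y_u^-\in\bar\sigma$ and $y_u^+\in\sigma$. For $s\in s_1\mathbb Z$ we have $sy_u^-\in\mathbb Z^N+W_\sigma$. So (4.3) gives $sy_u^-+G(y_u^+)\notin\mathbb Z^N$. We may therefore replace $\Psi_s$ in (4.2) by
$$y\mapsto sy_{1/2}^-+G(y_{1/2}^+).$$
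The map $y\mapsto(y^-_{1/2},y^+_{1/2})$ cuts each simplex $[v_0,\dots,v_N]$ into pieces, and sends them by affine isomorphisms onto the products $[v_0,\dots,v_j]\times[v_j,\dots,v_N]$.

*Step 4: polynomiality.* Fix finitely many values $s=ms_1$. Choose a $\mathbb Z^N$-periodic $N$-form of mass 1 around each lattice point, with support so close to $\mathbb Z^N$ that it avoids the corresponding images of $\partial P$. The total degree is the integral of its pullback.

On each product, integrate first over $[v_j,\dots,v_N]$. What remains is the integral over $m\Delta$ of a periodic $j$-form independent of $m$, where $\Delta=s_1[v_0,\dots,v_j]$ is a lattice simplex. For $j=0$ this is constant.

For $j\ge1$ and every $m\ge0$, the simplex $m\Delta$ is tiled by lattice translates of $j$ fixed hypersimplices, the $i$-th occurring $\binom{m+j-i}{j}$ times. To see this, cut $\{X\in\mathbb R_{\ge0}^{j+1}:\sum X_i=m\}$ by the unit cubes. So the integral is a polynomial in $m$ of degree at most $N$.

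Thus $B_x(ms_1)$ agrees with such a polynomial on every finite set of values of $m$, and hence is one. It takes integer values, so $B_x(ms_1)\equiv B_x(0)\pmod Q$ when $N!\,Q$ divides $m$. ∎

## 5. Dimension $4m-1$

Now $n=2m\geq 4$. Put $Q=|bP_{2n}|$. By [KeMi], the odd part of $Q$ is the product of $2^{2m-1}-1$ and the odd part of the numerator of $B_m/m$, where $B_m$ is the $m$-th Bernoulli number in the notation of [KeMi]. The first factor is prime to 15. The second has only irregular prime divisors, by the theorems of von Staudt and Kummer. So all odd primes dividing $Q$ are at least 7.

By (1.3), $\tau(g\oplus h)=\pm\sum_\beta\phi(\beta)$, where $\beta$ runs over the spectrum of $h$ and
$$\phi(\beta)=\sum_{\alpha\in \operatorname{Sp}_g}\operatorname{sgn}\sin\pi(\alpha+\beta).$$
By (1.5), $\phi(\beta+1)=-\phi(\beta)$. On the six consecutive intervals of length $\frac16$ in $[0,1]$, the values of $\phi$ are $-8,-6,-2,2,6,8$. Its jumps lie in $\frac16\mathbb Z\setminus\mathbb Z$.

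We begin with curves. For $\epsilon\in\{0,1\}$, $\gamma\ge1$ and distinct coprime positive integers $p,q$, put
$$a=\gamma p+1,\qquad b=\gamma q+\epsilon,\qquad d=aq+\epsilon p=bp+q.$$
Call $(\epsilon,\gamma,p,q)$ *good* if $d$ is prime to 6. The curve $z_1^bz_2+z_2^az_1^\epsilon$ has weights $p/d$ and $q/d$, and Milnor number $\mu=ab-(1-\epsilon)(a-1)$. Its spectrum is symmetric about 1, and the part below 1 consists of the numbers $(ip+lq)/d<1$ with $i,l\ge1$. So for good data $\sum\phi(\beta)=8\sigma(p,q)$, where
$$\sigma(p,q)=\mu-\tfrac12(C_1+C_5)-(C_2+C_3+C_4),\qquad C_j=\#\{i,l\ge1:\ ip+lq<jd/6\}. \tag{5.1}$$

For $c$ not divisible by 6, put $\delta(c)=\frac5{12}c^2-\kappa$, where $\kappa=\frac5{12},\frac13,\frac14$ according as $c\equiv\pm1,\pm2,3\pmod6$.

**Lemma 5.2:** *For good data and integers $u\ge0$,*
$$\sigma(p,q+up)=\sigma(p,q)+u\,\delta(a)\quad\text{if }6\nmid a,\ 6\mid ua,$$
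$$\sigma(p+uq,q)=\sigma(p,q)+u\,\delta(b)\quad\text{if }6\nmid b,\ 6\mid ub.$$
*Both substitutions preserve $d$ modulo 6.*

**Proof:** Under the first substitution, $d$ increases by $uap$ and $\mu$ by $ua(a-1)$. With $X=ja/6$,
$$C_j=\sum_{1\le l\le X}\Bigl\lfloor\frac{(X-l)q}{p}+\frac{j\epsilon}6\Bigr\rfloor .$$
Since $uX$ is an integer, $C_j$ increases by
$$u\sum_{1\le l\le X}(X-l)=\tfrac u2\bigl(X^2-X+\{X\}(1-\{X\})\bigr).$$
Inserting this in (5.1) gives the first formula. The second follows in the same way from $d=bp+q$; here $\mu$ increases by $ub(b-1)$. ∎

**Proposition 5.3:** *For every even $k\ge2$ and every integer $\sigma_0$ there are good data with $2(\gamma+\epsilon)=k$, $b\ge3$ and $\sigma\equiv\pm\sigma_0\pmod Q$.*

**Proof:** Let $Q'$ be the product of the odd primes dividing $Q$.

*Case 1: $k/2\not\equiv1\pmod3$.* Take $\epsilon=1$ and $\gamma=k/2-1$, which is prime to 3. Choose an even $p$ with $Q'\mid p$ and $\gamma p\equiv2\pmod 3$, so that $a\equiv3\pmod6$. Then $q=p+1$ gives good data. Each step $q\mapsto q+2p$ adds $(5a^2-3)/6$ to $\sigma$. This number is odd, and it is prime to $Q'$ because $a\equiv1\pmod{Q'}$. So all residues occur.

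*Case 2: $k/2\equiv4\pmod6$.* Take $\epsilon=1$ and $\gamma=k/2-1$, which is odd. Choose $p$ with $3Q'\mid p$ and $\gamma p\equiv-1\pmod4$, so that $a\equiv4\pmod{12}$. Again $q=p+1$ gives good data. Each step $q\mapsto q+3p$ adds $\frac54a^2-1$, which is prime to $Q$ for the same reasons.

*Case 3: $k/2\equiv1\pmod6$.* Take $\epsilon=0$, $\gamma=k/2=6e+1$ and $p=6$. For $e=0$, direct counting gives:

| $q$ | $d$ | $\mu$ | $C_1,\dots,C_5$ | $\sigma$ |
|---|---|---|---|---|
| 1 | 7 | 1 | 0, 0, 0, 0, 0 | 1 |
| 5 | 35 | 29 | 0, 1, 3, 6, 10 | 14 |
| 7 | 49 | 43 | 0, 1, 3, 8, 14 | 24 |

For general $e$ we have $d=7q+36eq$ and $\mu=\gamma(d-6)$. Raising the bound $X\geq 0$ in $ip+lq\le X$ by $pq$ adds $\lfloor X\rfloor+\frac12(p-1)(q-1)$ positive solutions. So $C_j$ exceeds its value at $e=0$ by
$$je\lfloor 7qj/6\rfloor+6q\tbinom{je}2+\tfrac52je(q-1).$$
It follows that
$$\sigma(6,1)=1+36e+90e^2,\quad \sigma(6,5)=14+174e+450e^2,\quad\sigma(6,7)=24+246e+630e^2.$$
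Modulo 4 these are $\pm1$, $2$ and $0$. Choose $q$ with $\sigma(6,q)\equiv\pm\sigma_0\pmod4$.

A step $q\mapsto q+36$ adds $\frac52(a^2-1)$, a multiple of 4. By such steps we arrange that $Q'\mid q$ and $b=\gamma q\equiv\pm3\pmod8$. Now each step $p\mapsto p+6q$ adds $\frac52(b^2-1)$, which is 4 times an integer prime to $Q$. So we reach $\pm\sigma_0$ modulo $Q$. ∎

Fix good data with $b\ge3$, and put $N=n-2$. Let $h_s$ be the chain ($\epsilon=0$) or loop ($\epsilon=1$) in $N$ variables with exponents
$$(1+s,\ \dots,\ 1+s,\ b+s,\ a+s).$$

**Proposition 5.4:** *For all sufficiently divisible $s>0$, the link of $g\oplus h_s$ lies in $\mathcal B_n$ and has Betti number $2(\gamma+\epsilon)$. Its Milnor fibre has signature $\tau\equiv\pm8\sigma(p,q)\pmod{8Q}$.*

**Proof:** At $s=0$ the weights are
$$\frac pd,\ \ 1-\frac pd,\ \dots,\ \frac pd,\ \ 1-\frac pd,\ \ \frac pd,\ \ \frac qd. \tag{5.5}$$
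So the numerical hypothesis of Lemma 1.6 holds at $s=0$, with our $\gamma$. We first show that it persists.

Let $A_s$ be the exponent matrix of the loop, or of the subchain in $z_j,\dots,z_N$ for some $j<N$. Put $D(s)=\det A_s$. Let $\Gamma(s)$ be the cokernel of the matrix $(A_s\,|\,\mathbf 1)$. Its order is $D(s)/d_j(s)$.

Let $e_i$ be the standard generators of $\Gamma(s)$. The columns of $A_s$ show that $e_N$ generates the group, and that $e_{N-1}=-(a+s)e_N$. Adding all these columns and subtracting $(2+s)\mathbf 1$ gives
$$(b-1)e_{N-1}+(a-2+\epsilon)e_N=0.$$
Thus $\Gamma(s)$ is killed by $D(s)$ and by
$$R(s)=(b-1)(a+s)-(a-2+\epsilon).$$

The polynomials $D$ and $R$ have no common root. For a chain, the possible roots of $D$ are $-1,-a,-b$. There $R$ takes the values $(b-2)(a-1)+1$, $2-a$ and $(b-2)\gamma(p-q)$. These are nonzero, since $b\ge 3$, $a$ is odd and $p\ne q$. For a loop, a common root would be a rational root of the monic polynomial $D$, hence an integer. Then $a+s=\pm1$, and $R(s)=0$ forces $a=b$, contrary to $p\ne q$.

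Hence one integer $\rho>0$ kills all the groups $\Gamma(s)$. If $\rho\mid s$, then
$$\Gamma(s)=\Gamma(s)/\rho\cong\Gamma(0)/\rho=\Gamma(0),$$
which has order $\gamma$. If $6\gamma\rho\mid s$, then also $d_j(s)=D(s)/\gamma\equiv d\pmod6$. For such $s$ all weights of $h_s$ have denominators prime to 6. Lemmas 1.6 and 1.4 now give the statement about homology.

For the signature, put $\operatorname{Box}=\sum t^{\,l\cdot w}$, summed over all $l$ with $1\le l_i\le a_i$, where $a_i$ are the exponents. Summing the geometric series and using $a_iw_i=1-w_{i+1}$, we find from (1.2) that
$$\operatorname{Sp}=\operatorname{Box}\quad\text{(loop)},\qquad\quad \operatorname{Sp}=\operatorname{Box}-t\operatorname{Sp}'\quad\text{(chain)}.$$
Here $\operatorname{Sp}'$ belongs to the subchain in $z_2,\dots,z_N$. These identities are formal, so they also hold at $s=0$.

Consequently $\sum\phi(\beta)$ is a constant plus a fixed integer combination of the numbers $B_x(s)$, taken for the loop or for the subchains, with $x\in\frac16\mathbb Z\setminus\mathbb Z$ and $0<x<N+1$. Since the denominators of the weights are prime to 6, Lemma 4.1 applies with $s_0=6\gamma\rho$. So for sufficiently divisible $s$, the sum $\sum\phi(\beta)$ is congruent modulo $8Q$ to its value at $s=0$.

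In (5.5) each pair of weights $w,1-w$ contributes a factor $t$ to (1.2). The spectrum at $s=0$ is therefore that of the curve, shifted by the integer $(N-2)/2$. So the value at $s=0$ is $\pm8\sigma(p,q)$. ∎

## 6. Proofs of the Main Theorems

**Proof of Theorems A and B:** Condition 3 implies condition 1, and condition 1 implies condition 2 by [Fuj, BlG]. Assume condition 2.

For odd $n$ apply Proposition 3.2. For even $n$ and $k=0$ the result is [LST, Theorem 1.1], whose examples have volumes tending to zero.

For even $n$ and even $k\ge2$, write $M=P_k\#\sigma_0\Sigma_1$. Choose good data by Proposition 5.3. By Propositions 5.4 and 1.1, the link of $g\oplus h_s$ is $P_k\#(\pm\sigma_0)\Sigma_1$ for all sufficiently divisible $s$. Up to orientation this is $M$. By Corollary 2.5 these links are Sasaki–Einstein for large $s$, and their volumes tend to zero.

All these metrics have Einstein constant $2n-2$. With this normalization, the volume is constant on each component of the moduli space of Einstein metrics [Bes, 12.52]. This gives infinitely many components and proves Theorem A. The manifolds in Theorem B lie in $\mathcal B_n$ and satisfy condition 2, so Theorem B follows. ∎

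**Proof of Theorem C:** We have $\Theta_7=bP_8$ and $\Theta_{11}=bP_{12}$, so existence follows from Theorem B.

Conversely, let $M$ be Sasakian. The obstructions to a stable framing lie in $H^i(M;\pi_iBO)$ for $i=n-1,\ n,\ 2n-1$. For $n=6$ these groups vanish.

For $n=4$ the only obstruction is $p_1/2\in H^4(M;\mathbb Z)$. Its real image is a basic class of the characteristic foliation. By the transverse hard Lefschetz theorem [ElK], every basic class of degree 4 is a multiple of $[d\eta]$, where $\eta$ is the contact form. Such a class vanishes in $H^4(M;\mathbb R)$. Since there is no torsion, $p_1/2=0$.

So $M$ can be stably framed. The $J$-homomorphism is onto in degrees 7 and 11, so the framing can be changed to one that bounds. Thus $M\in\mathcal B_n$, and Proposition 1.1 and Theorem A finish the proof. ∎
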